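\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mt}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Arf}{Arf}

\title{The Jones polynomial of slice links:\\
$R$-matrix and Burau representation at $t=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Jones polynomial of an $n$-component link with vanishing Milnor invariants is divisible by the Jones polynomial of the $n$-component unlink. The value of the quotient at $t=-1$ is congruent modulo 32 to the product of the signed determinants of the components. In particular, both properties hold for all topologically slice links. M.~Eisermann established them for ribbon links and asked whether they extend to slice links. We also extend his divisibility theorem from ribbon surfaces to all smooth surfaces in the 4-ball. The proof of the main result treats the $R$-matrix near $t=-1$ as a perturbation of the exterior power of the Burau matrix and constructs stationary points of the perturbed action from 2-adic representations of the link group.
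\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

A link in $S^3$ is slice if its components bound disjoint discs in $B^4$. The discs may be required to be smooth or only locally flat. The link is ribbon if it bounds smooth discs on which the radial function has no local maxima. The classical properties of ribbon links, such as those of the Alexander polynomial, come from homological calculations in the complement of the discs. Therefore they are shared by slice links.

M.~Eisermann \cite{Ei} found two properties of a different origin. Let $V_L(t)$ be the Jones polynomial of a link $L=K_1\cup\dots\cup K_n$, and divide it by the Jones polynomial of the $n$-component unlink:
\begin{equation}\label{W}
W_L(t)=\frac{V_L(t)}{(-t^{1/2}-t^{-1/2})^{n-1}}.
\end{equation}
He proved that if $L$ is ribbon, then
\begin{equation}\label{eis}
W_L(t)\in\ZZ[t^{\pm1}],\qquad
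W_L(-1)\equiv V_{K_1}(-1)\cdots V_{K_n}(-1)\pmod{32}.
\end{equation}
His argument applies skein relations to a ribbon diagram, and he asked whether the results remain true for slice links. A negative answer would provide a computable way to show that a slice link is not ribbon. For $n=2$ the first property only says that the determinant of $L$ is zero, which is classical for slice links. For $n\geq3$ it involves the derivatives of $V_L$ at $t=-1$, and we know of no earlier answer.

Related divisibility properties of the colored Jones polynomials were proved by S.~Suzuki for ribbon links \cite{Su1} and for boundary links \cite{Su2}. She conjectured that her results need only the vanishing of Milnor invariants, and J.-B.~Meilhan and Suzuki \cite{MS} obtained a version of this for the expansion at $t=1$. To our knowledge, the first property in (\ref{eis}) has been announced for boundary links by K.~Habiro.

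We will show that (\ref{eis}) holds for every link whose Milnor invariants vanish. Our method comes from L.~Rozansky's work \cite{Ro} on the $U(1)$-reducible contribution to the colored Jones polynomial. He regarded the $R$-matrix as a perturbation of the symmetric power of the Burau matrix, and so turned the trace of a braid into a perturbed Gaussian expression. His expansion has the Alexander polynomial in its denominators, so it is not defined for slice links with $n\geq 2$. We use the exterior power instead, and we expand at $t=-1$. The Gaussian is then fermionic, as in the model of L.~Kauffman and H.~Saleur \cite{KS}, and it makes sense even when it is degenerate. The order of vanishing of $V_L$ is controlled by the stationary points of the perturbed action. We will relate these points to representations of the link group.

\subsection{Notations, definitions and basic properties}

\subsubsection{Topological notations}

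We normalize the Jones polynomial by $V_{\rm unknot}=1$ and
\[
t^{-1}V_{L_+}-tV_{L_-}=(t^{1/2}-t^{-1/2})V_{L_0}.
\]
We set $W_\varnothing=1$. The number of components of $L$ is denoted by $|L|$, and the coefficient of degree $j$ in its Conway polynomial by $c_j(L)$.

We present $L$ as the closure of an $N$-strand braid
\begin{equation}\label{braid}
\beta=\sigma_{i_1}^{\ep_1}\cdots\sigma_{i_m}^{\ep_m},\qquad \ep_k=\pm1 .
\end{equation}
Braids are read downwards. In $\sigma_i$, the strand which enters at position $i+1$ passes over the other one.

\subsubsection{Milnor invariants}

Let $\pi$ be the group of $L$. Choose one meridian for each component, and let $F\to\pi$ be the resulting homomorphism from the free group of rank $n$. By Milnor's theorem \cite{Mi}, all Milnor invariants of $L$ vanish if and only if this homomorphism induces isomorphisms $F/F_k\cong\pi/\pi_k$ of all lower central quotients. This property passes to sublinks and implies that the linking numbers are zero. It holds for boundary links, and it is preserved by locally flat concordance \cite{St,Ca}.

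Throughout the paper $\ZZ_2$ and $\QQ_2$ denote the 2-adic integers and the 2-adic numbers.

\begin{lemma}\label{pro2}
Suppose that the Milnor invariants of $L$ vanish, and let $G$ be a pro-2 group. Then for any $g_1,\dots,g_n\in G$ there is a homomorphism $\pi\to G$ which sends the chosen meridians to $g_1,\dots,g_n$.
\end{lemma}

\begin{proof}
A finite 2-group is nilpotent, so for each finite continuous quotient of $G$ such a homomorphism exists and is unique. By uniqueness these homomorphisms are compatible, and we take their inverse limit.
\end{proof}

\subsubsection{Grassmann algebras}

A Grassmann algebra is the exterior algebra on finitely many odd generators. Suppose that the generators form two vectors $a=(a_1,\dots,a_M)$ and $b=(b_1,\dots,b_M)$. We write $b\cdot a=\sum b_ja_j$ and $bCa=\sum b_iC_{ij}a_j$. The Berezin integral $\int$ is the linear functional which vanishes in degrees below $2M$ and satisfies $\int e^{-b\cdot a}=1$. For any matrix $C$,
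\begin{equation}\label{gauss}
\int e^{-bCa}=\det C .
\end{equation}

Let $\cF$ be the exterior algebra over $\QQ(t)$ on $e_1,\dots,e_N$, with its basis of ordered monomials $e_I$. We denote the degree operator by $d$ and put $\Str O=\Tr\,(-1)^dO$. An $N\times N$ matrix $C$ induces an operator $\wedge C$ on $\cF$. If $O$ preserves the degree and $Oe_J=\sum_I O_{IJ}e_I$, then its \emph{symbol} is
\[
O(b,a)=\sum_{I,J}O_{IJ}\,b_{i_1}a_{j_1}\cdots b_{i_r}a_{j_r},
\qquad I=\{i_1<\dots<i_r\},\quad J=\{j_1<\dots<j_r\}.
\]
The symbol of $\wedge C$ is $e^{bCa}$, and $\Str(\wedge C)=\det(1-C)$.

\subsubsection{Burau representation and $R$-matrix}

The Burau matrix $B_i(t)$ of $\sigma_i$ differs from the identity only by the block
\[
\begin{pmatrix}1-t&t\\1&0\end{pmatrix}
\]
in positions $i,i+1$. Let $\Pi_i$ be the diagonal projection of $\cF$ onto the span of those $e_I$ for which $i,i+1\in I$. On this span $\wedge B_i(t)$ acts as multiplication by $-t$. Hence the operators
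\begin{equation}\label{R}
R_i^{\pm1}=\wedge B_i(t)^{\pm1}+(1+t^{\pm1})\,\Pi_i
\end{equation}
are mutually inverse.

Identify $\cF$ with the $N$-th tensor power of a plane with basis $f_0,f_1$, placing $f_1$ in the positions which belong to $I$. Then $R_i$ acts on two adjacent factors. It fixes $f_0\otimes f_0$ and $f_1\otimes f_1$, and
\[
f_1\otimes f_0\mapsto(1-t)\,f_1\otimes f_0+f_0\otimes f_1,\qquad
f_0\otimes f_1\mapsto t\,f_1\otimes f_0 .
\]
This is the $R$-matrix of the 2-dimensional module of quantum $sl_2$, written in the twisted basis of \cite{Ro}. The standard trace formula \cite{Tu} takes the form
\begin{equation}\label{Z}
(t^{1/2}+t^{-1/2})^n\,W_L(t)=t^{(w-N)/2}Z,\qquad
Z=\Tr\big(t^{d}R_{i_m}^{\ep_m}\cdots R_{i_1}^{\ep_1}\big)\in\ZZ[t^{\pm1}],
\end{equation}
where $w=\sum\ep_k$. Since $w-N+n$ is even, $W_L$ lies in $\ZZ[t^{\pm1}]$ if and only if $(1+t)^n$ divides $Z$.

\subsection{Results}

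\begin{mt}
Let $L=K_1\cup\dots\cup K_n$ be an oriented link in $S^3$ whose Milnor invariants all vanish. Then
\begin{itemize}
\item[(1)] the Jones polynomial of $L$ is divisible by that of the $n$-component unlink, that is, $W_L(t)\in\ZZ[t^{\pm1}]$;
\item[(2)] in the ring $\ZZ[t^{\pm1}]$,
\begin{equation}\label{cong}
W_L(t)\equiv V_{K_1}(t)\cdots V_{K_n}(t)\quad \bmod\ (t-1)^4(t^2+1).
\end{equation}
\end{itemize}
\end{mt}

\begin{corollary}\label{cor}
Both properties (\ref{eis}) hold for every link which is topologically concordant to a boundary link. In particular, they hold for every topologically slice link, and for such a link $W_L(-1)\equiv1\pmod 8$.
\end{corollary}

\begin{proof}
The Milnor invariants of these links vanish, and the modulus in (\ref{cong}) equals 32 at $t=-1$. For a slice knot $K$, the number $V_K(-1)=\Delta_K(-1)$ is an odd square by the Fox--Milnor condition.
\end{proof}

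Thus Eisermann's conditions can never show that a slice link is not ribbon. If a link violates one of them, then it has a non-zero Milnor invariant.

Eisermann also proved that $V_L$ is divisible by $(t^{1/2}+t^{-1/2})^{\chi-1}$ whenever $L$ bounds a ribbon surface of Euler characteristic $\chi>0$. The surface need not be connected or orientable. In Appendix~\ref{app} we remove the ribbon assumption from this statement as well.

\begin{theorem}\label{surf}
Suppose that $L$ bounds a smooth compact properly embedded surface $\Sigma\subset B^4$, not necessarily orientable, which has no closed components. If $\chi(\Sigma)>0$, then $V_L(t)$ is divisible by $(t^{1/2}+t^{-1/2})^{\chi(\Sigma)-1}$.
\end{theorem}

\begin{remark}
The proof of Main Theorem does not use the results of \cite{Ei}. The proof of Theorem~\ref{surf} does use them, and it gives a second, shorter proof of Claim~1 for smoothly slice links. We do not know whether Theorem~\ref{surf} holds for all locally flat surfaces.
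\end{remark}

\begin{remark}
The order of vanishing of $V_L$ at $t=-1$ can be smaller than the nullity of $L$, so the Burau matrix alone does not bound it in the way we need. The double branched cover of the $(4,4)$ torus link is a non-trivial circle bundle over a torus, so this link has nullity 2. However, its Jones polynomial $-t^{9/2}(1+t^2+t^4+2t^5+t^6+2t^7)$ has a simple zero at $t=-1$.
\end{remark}

\subsection{Path integral interpretation}

This subsection is heuristic and is not used in the proofs. The stationary points in Section~\ref{s2} assign to the arcs of a link diagram points of the supersphere $OSp(1|2)/Sp(2)$. They describe flat $OSp(1|2)$ connections whose holonomies around the meridians are reflections. The same supersphere appears in the spanning forest limit of the Potts model \cite{CJ}, and $OSp(1|2)$ Chern--Simons theory has been related to the Jones polynomial in \cite{MW}. If the Milnor invariants vanish, then the $n$ meridional holonomies can be prescribed freely. The action is then constant along $n$ pairs of odd directions, and each pair contributes one factor of $1+t$.

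\section{Calculating the Jones polynomial near $t=-1$}\label{s2}

Our expansion parameter is $h=-1-t$, so that $-t=1+h$.

\subsection{The trace as an integral}

Set $l=m+1$ and $M=Nl$. Let $\cG$ be the Grassmann algebra over $\ZZ$ with $2M$ generators $a^k_j,b^k_j$, where $1\leq j\leq N$ and $k\in\ZZ/l\ZZ$. We extend its scalars when necessary.

\begin{lemma}\label{trace}
For any degree-preserving operators $O_1,\dots,O_l$ on $\cF$,
\[
\Str(O_l\cdots O_1)=\int\prod_{k=1}^{l}O_k(b^k,a^{k-1})\,e^{-b^k\cdot a^k}.
\]
\end{lemma}

\begin{proof}
Both sides are linear in each $O_k$. The graded pieces of $\cF$ are pairwise non-isomorphic absolutely irreducible $GL_N$-modules, so the operators $\wedge C$ span the degree-preserving operators. If $O_k=\wedge C_k$, then both sides equal $\det(1-C_l\cdots C_1)$. For the right hand side this is (\ref{gauss}) applied to a cyclic block matrix.
\end{proof}

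Write $B_i=B_i(-1)$. We put $\ep_l=0$ and define the \emph{action}
\begin{equation}\label{S}
S=\sum_{k=1}^{l}\Big(b^kB_{i_k}^{\ep_k}a^{k-1}-b^k\cdot a^k
+\ep_k\,b^k_{i_k}b^k_{i_k+1}a^{k-1}_{i_k}a^{k-1}_{i_k+1}\Big)\in\cG .
\end{equation}
The term with $k=l$ is understood to be $b^l\cdot a^{l-1}-b^l\cdot a^l$.

\begin{proposition}\label{order}
There is an even element $S'\in\cG\otimes\QQ[[h]]$ without constant term in $a,b$ such that
\[
Z=h^M\int e^{S/h}\,e^{S'}.
\]
Consequently, if $S^{M-n+1}=0$, then $(1+t)^n$ divides $Z$.
\end{proposition}

\begin{proof}
The symbol of $\Pi_i$ is $-b_ib_{i+1}a_ia_{i+1}\exp\big(\sum_{j\neq i,i+1}b_ja_j\big)$. Its quartic factor annihilates the four variables which it contains. Hence by (\ref{R}) the symbols of $R_i$ and $R_i^{-1}$ are
\[
\exp\big(bB_i(t)a+h\,b_ib_{i+1}a_ia_{i+1}\big),\qquad
\exp\Big(bB_i(t)^{-1}a-\frac{h}{1+h}\,b_ib_{i+1}a_ia_{i+1}\Big).
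\]
Apply Lemma~\ref{trace} with $O_k=R_{i_k}^{\ep_k}$ for $k\leq m$ and with $O_l=(1+h)^d$, whose symbol is $e^{(1+h)b\cdot a}$. We obtain
\[
Z=\int\exp(Q_h+hU_h).
\]
Here $Q_h$ is linear in $b$, $U_h$ is quadratic in $b$, both have coefficients in $\QQ[[h]]$, and $Q_0+U_0=S$.

The integral sees only the terms of degree $M$ in $b$. Replacing $b$ by $b/h$, we get
\[
Z=h^M\int\exp\big((Q_h+U_h)/h\big).
\]
This is the required formula with $S'=(Q_h+U_h-S)/h$. If $S^{M-n+1}=0$, then $e^{S/h}$ has a pole of order at most $M-n$ at $h=0$. Therefore $Z\in h^n\QQ[[h]]$.
\end{proof}

\subsection{Stationary points}

Let $\Lambda=\Lambda_0\oplus\Lambda_1$ be the Grassmann algebra over $\ZZ_2$ with $2n$ generators $\xi_1,\eta_1,\dots,\xi_n,\eta_n$, split into its even and odd parts. A \emph{stationary point} is an assignment of elements of $\Lambda_1$ to the variables $a^k_j,b^k_j$ at which all first derivatives of $S$ vanish.

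\begin{lemma}\label{nil}
If there is a stationary point whose coordinates generate the algebra $\Lambda\otimes\QQ_2$, then $S^{M-n+1}=0$.
\end{lemma}

\begin{proof}
We work over $\QQ_2$. The point defines a parity-preserving surjection $\phi\colon\cG\to\Lambda$. Choose odd elements $u_1,\dots,u_{2n}$ of $\cG$ which $\phi$ maps to the generators of $\Lambda$. Their linear parts are independent, so they can be completed to a system of free odd generators of $\cG$ by elements $v_1,\dots,v_{2M-2n}$. After subtracting from each $v_j$ an odd polynomial in $u$, we may assume that $\phi(v_j)=0$.

Let $I$ be the ideal generated by the $v_j$, and write
\[
S\equiv S_0(u)+\sum_jv_jS_j(u)\pmod{I^2}.
\]
By the chain rule, $\phi$ annihilates the derivatives of $S$ with respect to $u$ and $v$. Since $\phi$ is injective on polynomials in $u$, all $S_j$ vanish and $S_0$ is constant. This constant is zero by (\ref{S}). Thus $S\in I^2$. A product of more than $2M-2n$ elements of $I$ is zero, which proves the lemma.
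\end{proof}

Let us write the stationarity equations explicitly. Differentiating $S$ from the left with respect to $b^k$ and from the right with respect to $a^{k-1}$, we obtain equations which relate the levels $k-1$ and $k$. In a position $j$ which does not take part in the $k$-th crossing, and in every position if $k=l$, they say that
\[
a^k_j=a^{k-1}_j,\qquad b^k_j=b^{k-1}_j .
\]
Label the two positions of a crossing of sign $\ep$ by $1$ and $2$, and mark the variables of level $k$ with primes. Then the remaining equations are
\begin{equation}\label{eq}
a'=B^{\ep}a+\ep\,a_1a_2\begin{pmatrix}b_2'\\-b_1'\end{pmatrix},\qquad
b=(B^{\ep})^{T}b'+\ep\,b_1'b_2'\begin{pmatrix}-a_2\\a_1\end{pmatrix},\qquad
B=\begin{pmatrix}2&-1\\1&0\end{pmatrix}.
\end{equation}

\subsection{Solving the equations at a crossing}

We record a pair $a,b\in\Lambda_1$ as a point of the set
\[
\Sph=\{(z,a,b)\mid a,b\in\Lambda_1,\ z=1+ab\}.
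\]
For points $p_j=(z_j,a_j,b_j)\in\Sph$ we put $\nu_j=a_jb_j$. The calculations below use only the rules
\[
z_j^{\pm1}=1\pm\nu_j,\qquad \nu_j^2=0,\qquad z_ja_j=a_j,\qquad z_jb_j=b_j .
\]
Define a map $r\colon\Sph^2\to\Sph^2$, $r(p_1,p_2)=(p_1',p_2')$, by
\begin{equation}\label{r}
\begin{aligned}
a_1'&=2z_2a_1-z_1a_2,&\qquad b_1'&=-z_1^{-1}b_2,\\
a_2'&=z_2a_1,& b_2'&=z_2^{-1}b_1+2z_1^{-1}b_2 .
\end{aligned}
\end{equation}
Multiplying these expressions, we find that
\begin{equation}\label{prod}
z_1'=z_2-2a_1b_2,\qquad z_2'=z_1+2a_1b_2,\qquad
a_1'a_2'=a_1a_2,\qquad b_1'b_2'=b_1b_2 .
\end{equation}

\begin{lemma}\label{local}
Equations (\ref{eq}) hold at a positive crossing if $r$ maps the upper pair of points to the lower pair. They hold at a negative crossing if $r$ maps the lower pair to the upper pair.
\end{lemma}

\begin{proof}
Let $(p_1',p_2')=r(p_1,p_2)$. We write column vectors as rows. By (\ref{r}) and (\ref{prod}),
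\begin{align*}
a'-Ba&=(2\nu_2a_1-\nu_1a_2,\ \nu_2a_1)=a_1a_2\,(b_2',-b_1'),\\
b-B^Tb'&=(\nu_2b_1,\ \nu_1b_2)=b_1'b_2'\,(-a_2,a_1).
\end{align*}
These are equations (\ref{eq}) for $\ep=1$. Similarly,
\begin{align*}
a-B^{-1}a'&=(-\nu_2a_1,\ -\nu_1a_2)=-a_1'a_2'\,(b_2,-b_1),\\
b'-(B^{-1})^Tb&=(\nu_1b_2,\ -\nu_2b_1-2\nu_1b_2)=-b_1b_2\,(-a_2',a_1').
\end{align*}
These are equations (\ref{eq}) for $\ep=-1$ with the two levels interchanged.
\end{proof}

\subsection{Passing to reflections}

The set $\Sph$ lies in the $\Lambda_0$-module $E=\Lambda_0\oplus\Lambda_1\oplus\Lambda_1$. We equip $E$ with the symmetric $\Lambda_0$-bilinear form
\[
\langle(z,a,b),(\tilde z,\tilde a,\tilde b)\rangle=z\tilde z-a\tilde b-\tilde ab .
\]
An element of $\Lambda$ with non-zero constant term is not a zero divisor. Hence $z^2=1+2ab$ has only one solution $z\in\Lambda_0$ with constant term 1, namely $1+ab$. Thus $\Sph$ consists of the vectors $y$ such that $\langle y,y\rangle=1$ and the first coordinate of $y$ has constant term 1.

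For $y\in\Sph$ and $p=(z_p,a_p,b_p)\in\Sph$ we define $\Lambda_0$-linear maps of $E$ by
\[
s_y(x)=2\langle y,x\rangle y-x,\qquad
\lambda_p(z,a,b)=(z-2a_pb,\ 2za_p-z_pa,\ -z_p^{-1}b).
\]
The reflection $s_y$ is an involution and an isometry. The map $\lambda_p$ is invertible, because it is triangular with invertible diagonal entries when the coordinates are ordered as $b,z,a$. It is an isometry, because
\[
(z-2a_pb)^2+2(2za_p-z_pa)z_p^{-1}b=z^2-2ab .
\]
Both maps preserve the condition on the constant term, so they restrict to bijections of $\Sph$.

\begin{lemma}\label{ident}
If $(p_1',p_2')=r(p_1,p_2)$, then
\[
p_1'=\lambda_{p_1}(p_2),\qquad
\lambda_{p_1'}\lambda_{p_2'}=\lambda_{p_1}\lambda_{p_2},\qquad
\lambda_{p_1'}(p_2')=s_{p_1'}(p_1).
\]
\end{lemma}

\begin{proof}
The first identity is read off from (\ref{r}) and (\ref{prod}).

For the second one, put $\zeta=z_1z_2$ and $c=a_1-z_1a_2$. Then
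\[
\lambda_{p_1}\lambda_{p_2}(z,a,b)=(z+2\zeta^{-1}cb,\ 2zc+\zeta a-4a_1a_2b,\ \zeta^{-1}b).
\]
By (\ref{prod}), the map $r$ preserves $\zeta$ and $a_1a_2$. It also preserves $c$, because $z_1'a_2'=z_2^2a_1$ and $2z_2-z_2^2=1$.

Both sides of the third identity lie in $\Sph$, so it suffices to compare their odd coordinates. We have
\[
z_2'a_1'=2a_1+4\nu_2a_1-a_2-2\nu_1a_2,\qquad (z_1')^{-1}=z_2^{-1}+2a_1b_2 .
\]
Therefore the odd coordinates of $\lambda_{p_1'}(p_2')$ are
\begin{equation}\label{both}
3a_1+6\nu_2a_1-2a_2-4\nu_1a_2,\qquad -b_1+2\nu_2b_1-2b_2+4\nu_1b_2 .
\end{equation}
On the other hand, $\mu=\langle p_1',p_1\rangle=z_1^{-1}z_2-a_1b_2+a_2b_1$, and
\[
\mu a_1'=2a_1+3\nu_2a_1-a_2-2\nu_1a_2,\qquad
\mu b_1'=\nu_2b_1-b_2+2\nu_1b_2 .
\]
Hence $2\mu a_1'-a_1$ and $2\mu b_1'-b_1$ are also given by (\ref{both}).
\end{proof}

A \emph{coloring} of the closed braid (\ref{braid}) assigns a point of $\Sph$ to each arc of its diagram, in such a way that at every crossing the reflection in the color of the over-arc interchanges the colors of the two under-arcs. Let $y^k\in\Sph^N$ be the list of colors after the first $k$ crossings. Then
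\[
y^k=A_{i_k}^{\ep_k}(y^{k-1}),\qquad y^m=y^0,
\]
where $A_i$ replaces $(y_i,y_{i+1})$ by $(y_{i+1},s_{y_{i+1}}(y_i))$.

We pass from colorings to stationary points by the change of variables
\[
\Gamma\colon\Sph^N\to\Sph^N,\qquad
\Gamma(p)_j=\lambda_{p_1}\cdots\lambda_{p_{j-1}}(p_j).
\]
Maps of this form are a standard tool for set-theoretic solutions of the Yang--Baxter equation \cite{So,LV}. The map $\Gamma$ is bijective, since $p_1,p_2,\dots$ can be recovered one after another.

\begin{proposition}\label{col}
For any coloring, the odd coordinates of $p^k=\Gamma^{-1}(y^k)$, $0\leq k\leq m$, form a stationary point of $S$.
\end{proposition}

\begin{proof}
Let $r_i$ denote $r$ acting in positions $i,i+1$. We claim that $\Gamma r_i=A_i\Gamma$. Put $y=\Gamma(p)$, $(p_i',p_{i+1}')=r(p_i,p_{i+1})$ and $g=\lambda_{p_1}\cdots\lambda_{p_{i-1}}$. By the first identity of Lemma~\ref{ident}, $y_i=g(p_i)$ and $y_{i+1}=g(p_i')$. By the third identity, the entries of $\Gamma r_i(p)$ in positions $i$ and $i+1$ are
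\[
g(p_i')=y_{i+1},\qquad g\,s_{p_i'}(p_i)=s_{y_{i+1}}(y_i),
\]
where we used that $g$ is an isometry. The earlier entries are unchanged, and so are the later ones by the second identity. This proves the claim.

It follows that $p^k=r_{i_k}(p^{k-1})$ if $\ep_k=1$, and $p^{k-1}=r_{i_k}(p^k)$ if $\ep_k=-1$. Also $p^m=p^0$. By Lemma~\ref{local}, all stationarity equations hold.
\end{proof}

\section{2-adic arguments}

\subsection{Proof of Claim 1 of Main Theorem}

Let $G$ be the group of $\Lambda_0$-linear isometries of $E$ which map $\Sph$ onto itself and induce the identity on $E/2E$. The module $E$ is free of finite rank over $\ZZ_2$, and $G$ is a closed subgroup of the kernel of $GL(E)\to GL(E/2E)$. Hence $G$ is a pro-2 group. It contains every reflection $s_y$, and $gs_yg^{-1}=s_{g(y)}$ for $g\in G$.

A point $y\in\Sph$ is determined by $s_y$. Indeed, if $s_y=s_{\tilde y}$, then $s_y(\tilde y)=\tilde y$. This means that $\tilde y=\gamma y$ with $\gamma=\langle y,\tilde y\rangle$. Then $\gamma^2=1$ and $\gamma$ has constant term 1, so $\gamma=1$.

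For each component $K_j$ choose an arc of the diagram which belongs to $K_j$ and meets the top of the braid. By Lemma~\ref{pro2} there is a homomorphism $\rho\colon\pi\to G$ which sends the Wirtinger generators of these arcs to the reflections in the points
\[
(1+\xi_j\eta_j,\ \xi_j,\ \eta_j)\in\Sph,\qquad 1\leq j\leq n.
\]
Every Wirtinger generator is conjugate to one of the chosen ones. Therefore $\rho$ sends it to $s_y$ for a unique $y\in\Sph$. The Wirtinger relations say that these points $y$ form a coloring.

By Proposition~\ref{col} we obtain a stationary point $(p^k)$. All $\xi_j$ and $\eta_j$ occur among the coordinates of $y^0=\Gamma(p^0)$, and those are polynomials in the odd coordinates of $p^0$. Thus the coordinates of the stationary point generate $\Lambda$. Lemma~\ref{nil} gives $S^{M-n+1}=0$, and Proposition~\ref{order} shows that $(1+t)^n$ divides $Z$. By (\ref{Z}), $W_L\in\ZZ[t^{\pm1}]$. \qed

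\subsection{Proof of Claim 2 of Main Theorem}

We use three published facts about a non-empty link $L$ whose linking numbers are all zero. Put
\[
\Phi_L=\sum_{L'\subset L}(-1)^{|L|-|L'|}\,W_{L'},
\]
where the sum runs over all sublinks, including the empty one.
\begin{itemize}
\item[(a)] $\Phi_L=O\big((t-1)^{|L|+1}\big)$ as $t\to1$. If $|L|=2$, then the coefficient of $(t-1)^3$ is a fixed multiple of $c_3(L)$ (T.~Ohtsuki \cite{Oh}; X.-S.~Lin and Z.~Wang \cite{LW}).
\item[(b)] $W_L(\sqrt{-1})=(-1)^{\Arf L}$ (H.~Murakami \cite{Mu}).
\item[(c)] $\Arf L\equiv\sum_{\varnothing\neq L'\subset L}c_{|L'|+1}(L')\pmod2$ (J.~Hoste \cite{Ho}).
\end{itemize}
We also need the following well-known lemma.

\begin{lemma}\label{alex}
If a link has at least two components and its Milnor invariants vanish, then its Conway polynomial is zero.
\end{lemma}

\begin{proof}
The affine maps $x\mapsto\tau x+\gamma$ with $\tau\in1+2\ZZ_2$ and $\gamma\in\ZZ_2$ form a pro-2 group. Fix $\tau\neq1$. By Lemma~\ref{pro2} there is a representation of the link group which sends one chosen meridian to $x\mapsto\tau x$ and the others to $x\mapsto\tau x+1$. The translation parts of the images of the Wirtinger generators form a non-constant solution of the linear system given by the Alexander matrix at $\tau$. The constants are also solutions, so this matrix has corank at least 2. Hence the one-variable Alexander polynomial vanishes at infinitely many values of $\tau$.
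\end{proof}

Now let $L$ be as in Main Theorem. By Lemma~\ref{alex}, all its sublinks with at least two components have zero Conway polynomial. By (a), $\Phi_{L'}=O((t-1)^4)$ for each of these sublinks, while $\Phi_{K_j}=V_{K_j}-1=O((t-1)^2)$. Inverting the definition of $\Phi$, we get
\[
W_L=\sum_{L'\subset L}\Phi_{L'}\equiv1+\sum_{j=1}^n(V_{K_j}-1)
\equiv\prod_{j=1}^nV_{K_j}\quad\bmod\ (t-1)^4 .
\]
By (c), $\Arf L\equiv\sum_j\Arf K_j$, and then (b) shows that $W_L-\prod_jV_{K_j}$ vanishes at $t=\sqrt{-1}$. By Claim~1 this difference lies in $\ZZ[t^{\pm1}]$. It is divisible by the coprime monic polynomials $(t-1)^4$ and $t^2+1$, hence by their product. \qed

\section*{Appendix}
\appendix

\section{Smooth surfaces in the 4-ball}\label{app}

Here we prove Theorem~\ref{surf}. By a ribbon surface we mean a smooth surface in $B^4$ on which the radial function is Morse and has no local maxima. We use the Kauffman bracket, normalized to be 1 on the empty link, and we put $\delta=-A^2-A^{-2}$. Up to a unit, $\langle L\rangle=\delta\,V_L(A^{-4})$. In this notation the theorem of \cite{Ei} says that $\delta^\chi$ divides $\langle L\rangle$ if $L$ bounds a ribbon surface of Euler characteristic $\chi>0$.

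\begin{lemma}\label{tangle}
Let $L$ and $\Sigma$ be as in Theorem~\ref{surf}. There is a cylinder $D^2\times[0,1]\subset S^3$ which meets $L$ in a trivial string link, and a pure string link $u$, with the following property. For every $j\geq1$, the link $L_j$ obtained from $L$ by replacing the trivial string link with $u^j$ bounds a ribbon surface of Euler characteristic $\chi(\Sigma)$.
\end{lemma}

\begin{proof}
Isotope $\Sigma$ so that the minima of the radial function come first, the saddles lie at one level, and the maxima come last. We obtain a trivial link $U$, contained in a ball disjoint from $L$, and $s$ disjoint bands attached to $L\cup U$, such that surgery along the bands gives a trivial link. If $U$ has $k$ components and the resulting trivial link has $p$ components, then $\chi(\Sigma)=k-s+p$.

Consider the graph which has one vertex for each circle of $U$, one more vertex for the whole of $L$, and one edge for each band. It is connected, since $\Sigma$ has no closed components. Choose $k$ bands which form a spanning tree, and let $L_1$ be the result of surgery along them. The other $s-k$ bands turn $L_1$ into the trivial link with $p$ components. So $L_1$ bounds a ribbon surface of Euler characteristic $\chi(\Sigma)$.

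Choose a bridge decomposition of $L$. One of its two balls is a regular neighborhood of a tree which meets each bridge in that ball once. By general position, this tree can be moved off the bands and off the ball containing $U$, by an isotopy which preserves $L$. Shrink the neighborhood accordingly. The complementary ball then contains $U$ and the bands, and it meets $L$ in a trivial tangle. We identify it with a cylinder containing a trivial string link.

Each of the $k$ chosen bands fuses one more circle of $U$ to the arcs. So surgery along them produces a pure string link $u$ with no closed components. Finally, $L_{j+1}$ is obtained from $L_j$ by inserting one more copy of $u$, that is, by adding $k$ split trivial circles and $k$ bands. This adds $k$ minima and $k$ saddles to a ribbon surface and does not change its Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surf}]
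Regard a diagram of $u$ as an element of the Temperley--Lieb algebra, which is a free module of finite rank over $\ZZ[A^{\pm1}]$. Modulo the maximal ideal $\mathfrak m=(2,A-1)$, the class of a tangle is unaffected by crossing changes and by changes of framing. These moves turn $u$ into the trivial string link, so $u\equiv1\pmod{\mathfrak m}$. Hence the determinant $D$ of left multiplication by $u$ satisfies $D\equiv1\pmod{\mathfrak m}$.

By the Cayley--Hamilton theorem, $D\cdot1$ is a $\ZZ[A^{\pm1}]$-linear combination of the powers $u^j$ with $j\geq1$. Closing up with the part of $L$ outside the cylinder, we see that $D\langle L\rangle$ is a linear combination of the brackets $\langle L_j\rangle$ with $j\geq1$. By Lemma~\ref{tangle} and Eisermann's theorem, each of them is divisible by $\delta^{\chi(\Sigma)}$. The element $\delta=-A^{-2}(A^4+1)$ is prime and lies in $\mathfrak m$, so it does not divide $D$. Therefore $\delta^{\chi(\Sigma)}$ divides $\langle L\rangle$.
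\end{proof}

\end{document}
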